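\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\osc}{\mathrm{osc}}
\DeclareMathOperator{\dv}{div}

\title[Entropy production outside the jump set]{Entropy production outside the jump set for multidimensional scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every genuinely nonlinear scalar conservation law with $C^3$ flux in $d\geq2$ space dimensions has a bounded weak solution whose entropy production is a measure that is not concentrated on the jump set, nor on any rectifiable set of codimension one. The same construction gives a solution with a set of positive $\H^d$ measure consisting of points that are neither Lebesgue points nor jump points. This answers in the negative, for solutions with finite entropy production, two questions left open by De~Lellis, Otto and Westdickenberg.
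\end{abstract}

\maketitle

\section{Introduction}

A basic question about weak solutions of conservation laws is whether entropy can be produced anywhere other than on shocks. Let $\Omega=(0,1)\times\R^d$ and $F\in C^3(\R;\R^d)$, and set $f(w)=(w,F(w))$. We denote the points of $\Omega$ by $x=(t,x')$ and consider bounded distributional solutions of
\begin{equation}\label{eq:law}
\dv f(u)=\partial_tu+\dv_{x'}F(u)=0\qquad\text{in }\Omega .
\end{equation}
The flux is \emph{genuinely nonlinear} if no function $\xi\cdot F$ with $\xi\neq0$ is affine on an interval. The \emph{jump set} $J_u$ consists of the points $x$ at which $u(x+r\,\cdot)$ converges in $L^1(B_1)$, as $r\to0$, to a function taking two different constant values on two complementary half-balls.

\begin{definition}
A bounded solution of \eqref{eq:law} has \emph{finite entropy production} if, for every $\eta\in C^2(\R)$,
\[
\mu^\eta_u:=-\dv\Psi_\eta(u),\qquad\text{where }\Psi_\eta'=\eta'f',
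\]
is a Radon measure. We write $\mu_u$ for the measure associated with $\eta(w)=w^2/2$.
\end{definition}

Kruzhkov's entropy solutions are those with $\mu_u^\eta\geq0$ for all convex $\eta$. Solutions with finite entropy production need not be in $BV$. Nevertheless De~Lellis, Otto and Westdickenberg \cite{DOW} proved that, for genuinely nonlinear fluxes, they have one-sided traces on a rectifiable set of codimension one and vanishing mean oscillation at $\H^d$-almost every other point. Two properties of $BV$ solutions were left open (see also \cite{COW,Mar1}).
\begin{itemize}
\item[(Q1)] Is $\mu_u^\eta$ concentrated on $J_u$?
\item[(Q2)] Is $\H^d$-almost every point outside $J_u$ a Lebesgue point of $u$?
\end{itemize}
For Burgers' equation with $d=1$ the answer to (Q1) is yes, by a theorem of Marconi \cite{Mar1}. We show that for $d\geq2$ both answers are no. All we need from the flux is that
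\begin{equation}\label{eq:hyp}
F''(\bar w)\text{ and }F'''(\bar w)\text{ are linearly independent for some }\bar w\in\R.
\end{equation}
When $d\ge2$ this holds for every genuinely nonlinear flux: if it fails, then $F''$ has constant direction on each interval where it does not vanish. The model case is
\[
\partial_tu+\partial_{1}(u^2/2)+\partial_{2}(u^3/3)=0 .
\]

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $F\in C^3(\R;\R^d)$ satisfy \eqref{eq:hyp}. There exist a solution $u$ of \eqref{eq:law} with finite entropy production and a compact set $K\subset\Omega$ such that
\[
\mu_u(K)>0\qquad\text{and}\qquad K\cap J_u=\emptyset .
\]
Moreover $|\mu_u|(K\cap R)=0$ for every countably $\H^d$-rectifiable set $R$.
\end{theorem}

Question (Q2) is answered in Theorem \ref{thm:leb}. Our solutions are not Kruzhkov solutions, and we do not settle (Q1) in that smaller class. The entropy inequalities can, however, be made to fail by an arbitrarily small amount; see Subsection \ref{sec:kru}.

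The construction has a point in common with Del~Nin's proof \cite{DN} that $J_u$ is rectifiable for every $u\in L^1_{loc}$. That proof is based on the quantity
\[
\osc(u,B):=\inf_{c\in\R}\fint_B|u-c| .
\]
At a jump point the oscillation stays above a positive threshold at \emph{all} small scales. Such a point therefore cannot be the center of a small ball on which the oscillation has dropped to a fraction $\tau$ of the threshold. In \cite{DN} these balls fill a cone, which is then free of jump points with that threshold. Here we move almost all of the entropy production of a shock into balls where the oscillation has dropped by a factor $\tau$, and then we repeat.

To state this step let $d=2$, and fix a small interval $I=[w_*,w^*]$ around $\bar w$, specified in \eqref{eq:cubic}. A \emph{polyhedral solution} is a solution $u:\Omega\to I$ that is constant on each of the open cells into which finitely many planes cut $\Omega$.

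\begin{definition}[Patches and fronts]
A \emph{patch} of $u$ of \emph{type} $(a,b,\nu)$, where $a\neq b$ and $|\nu|=1$, is a finite union $P\subset\Omega$ of compact polygons such that, near each $x\in P$,
\begin{equation}\label{eq:pure}
u(y)=a\ \text{ if }\nu\cdot(y-x)<0,\qquad u(y)=b\ \text{ if }\nu\cdot(y-x)>0 .
\end{equation}
Its \emph{profile} is the function $g(w)=\nu\cdot(f(w)-f(a))$. The type is \emph{regular} if $a$ and $b$ are interior to $I$, $g$ takes both signs in the interior of $I$, and $g(w^*)\neq0$. A \emph{front of strength at most $L$} is a finite disjoint union of patches of regular types with $0<b-a\leq L$ and $g>0$ on $(a,b)$.
\end{definition}

The Rankine--Hugoniot condition reads $g(b)=0$. Orient all the jumps of a polyhedral solution so that $a<b$. An integration by parts gives the first formula below, and the second is a definition:
\begin{equation}\label{eq:prod}
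\mu_u^\eta=\Big(\int_a^b\eta''g\Big)\H^2\llcorner J_u,\qquad m_u^\pm:=\Big(\int_a^bg^\pm\Big)\H^2\llcorner J_u .
\end{equation}
Thus $\mu_u=m_u^+-m_u^-$, and $m_u^-$ measures the failure of the entropy inequalities. On small balls centered on a front, the oscillation of $u$ is at most the strength of the front.

\begin{proposition}\label{prop:main}
Let $u$ be a polyhedral solution with $m_u^-(\Omega)<\infty$, and let $K$ be a front of $u$ of strength at most $L$. Given $0<\tau<1$ and $\eps>0$, there is a polyhedral solution $\tilde u$ with a front $\tilde K$ of strength at most $\tau L$, contained in the $\eps$-neighborhood of $K$, such that
\[
\|\tilde u-u\|_{L^1(\Omega)}\leq\eps,\qquad \mu_{\tilde u}(\tilde K)\geq\mu_u(K)-\eps,\qquad m^-_{\tilde u}(\Omega)\leq m_u^-(\Omega)+\eps .
\]
\end{proposition}

\begin{remark}
The earlier results on (Q1) and (Q2) known to us all point in the positive direction.
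\begin{enumerate}
\item For $BV$ solutions both properties follow from the Federer--Vol'pert theorem and the chain rule \cite{AFP}.
\item For Kruzhkov solutions with $d=1$, concentration on a rectifiable set was proved by De~Lellis and Rivi\`ere \cite{DR} under a nonlinearity assumption, and by Bianchini and Marconi \cite{BM} for general smooth fluxes. Marconi \cite{Mar1} removed the sign condition for Burgers' equation. The restriction $d\geq2$ in Theorem \ref{thm:main} is therefore necessary.
\item For Kruzhkov solutions in any dimension, under a quantitative nonlinearity assumption, Silvestre \cite{Sil} proved continuity outside the singular set of \cite{DOW}, and that the entropy production vanishes outside its closure.
\item For solutions with finite entropy production, the set of non-Lebesgue points has dimension at most $d$. This is due to Lamy and Otto \cite{LO} for Burgers' equation, and to Marconi \cite{Mar2} in any dimension under a quantitative nonlinearity assumption.
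\end{enumerate}
\end{remark}

\begin{remark}
The dimension enters twice. First, when $d=2$ the two states of a shock do not determine its normal, so the shock can be corrugated. Non-planar shocks with two states were studied by Serre \cite{Ser}, and our iterated use of them is modeled on the laminations of convex integration \cite{MS}. Second, a long thin pipe in $\R^3$ has small area, which lets us carry away the errors created by a corrugation at almost no cost. We also use the familiar fact that weak non-admissible jumps are very cheap, as in the examples of De~Lellis and Westdickenberg \cite{DW}.
\end{remark}

\section{Proofs}

Until the last step of the proof of Theorem \ref{thm:main} we take $d=2$. Exchanging the two space variables if necessary, we assume $\det(f',f'',f''')(\bar w)>0$. Using divided differences, set
\[
N(a,b,c)=f[a,b]\times f[a,b,c],\qquad D(a,b,c,w)=N(a,b,c)\cdot f[a,b,c,w].
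\]
These functions are continuous, and $D(\bar w,\bar w,\bar w,\bar w)>0$. By Newton's interpolation formula we can fix $I$ and $D_0>0$ so that, for $a,b,c,w\in I$,
\begin{equation}\label{eq:cubic}
N(a,b,c)\cdot(f(w)-f(a))=D\,(w-a)(w-b)(w-c),\qquad D_0\leq D\leq 2D_0 .
\end{equation}
In particular, four distinct points of $f(I)$ are never coplanar. Also, if $a,b,c$ are distinct interior points of $I$ and $\nu$ is parallel to $N(a,b,c)$, then the type $(a,b,\nu)$ is regular.

\subsection{Simplified version}
We first describe the mechanism for $f(w)=(w,w^2,w^3)$, ignoring what happens at the edges of the patches. The profiles of the jumps between $0$ and $1$ are, up to a factor, the polynomials of degree at most three that vanish at $0$ and $1$. For small $\theta>0$ consider the identity
\[
(1-2\theta)\,w(1-w)=w(w-\theta)(1-w)+w(1-\theta-w)(1-w).
\]
It says that a flat shock with the profile on the left can be replaced by a zigzag whose facets have the two profiles on the right. The entropy production does not change, because it is linear in the profile.

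The first new profile vanishes at $\theta$. Its facets can therefore be split into two parallel jumps, from $0$ to $\theta$ and from $\theta$ to $1$. The weak jump is not admissible, but it only costs $O(\theta^3)$. The other facets split at $1-\theta$. So the strength has been multiplied by $1-\theta$ at a relative cost $O(\theta^3)$, and about $1/\theta$ repetitions halve it at a cost $O(\theta^2)$. The real work is to perform these two operations on a bounded patch while solving \eqref{eq:law} exactly.

\subsection{Corrugating and splitting a patch}

\begin{lemma}\label{lem:insert}
Let $P$ be a patch of a polyhedral solution $u$, of regular type $(a,b,\nu)$ and with profile $g$. Consider one of the following situations.
\begin{itemize}
\item[(i)] We have $\nu=\alpha_1\nu_1+\alpha_2\nu_2$, where $\alpha_1,\alpha_2>0$ and $\nu_1,\nu_2$ are linearly independent unit vectors orthogonal to $f(b)-f(a)$. The new types are $(a,b,\nu_1)$ and $(a,b,\nu_2)$.
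\item[(ii)] We have $g(c)=0$ for an interior point $c\neq a,b$ of $I$. The new types are $(a,c,\nu)$ and $(c,b,\nu)$, and $\alpha_1=\alpha_2=1$.
\end{itemize}
For every $\eps>0$ there are a polyhedral solution $\tilde u$ and a bounded, relatively closed polyhedral set $Z\subset\Omega$, with $\tilde u=u$ outside $Z$, such that:
\begin{itemize}
\item[(a)] $|Z|+\H^2((Z\cap J_u)\setminus P)<\eps$;
\item[(b)] $\tilde u$ has disjoint patches $P_1,P_2\subset Z$ of the two new types, lying in the $\eps$-neighborhood of $P$, with $\alpha_i\H^2(P)-\eps\leq\H^2(P_i)\leq\alpha_i\H^2(P)$;
\item[(c)] $\H^2((Z\cap J_{\tilde u})\setminus(P_1\cup P_2))<\eps$.
\end{itemize}
\end{lemma}

By (a), a patch of $u$ disjoint from $P$ becomes a patch of $\tilde u$ disjoint from $Z$ once we remove from it a part of area less than $\eps$. Hence the lemma can be applied to finitely many disjoint patches one after another, with arbitrarily small total error. We do this trimming without further mention.

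\begin{proof}
1. \emph{Stream lines.} The field $X=f(w^*)-f(u)$ is constant on cells and divergence free, so its normal component is continuous across faces. By a face we mean a relatively open two-dimensional face of a cell, possibly contained in $\partial\Omega$. The time component of $X$ is $w^*-u\ge0$, and $|X|\leq\Lambda(w^*-u)$ with $\Lambda=\max_I|f'|$.

A \emph{stream line} is a polygonal curve from $\{t=0\}$ to $\{t=1\}$ made of finitely many segments, each of which crosses a cell from a face to a face in the direction $X\neq0$. Since cells are convex, the segments are transversal to these faces. Time increases strictly along a stream line, and two stream lines are either equal or disjoint. By transversality, the points of a face that lie on stream lines form an open set, on which the vertices of the stream line are locally affine functions of the point.

We claim that this open set has full measure in every face where the normal component $X_n$ of $X$ is not zero. Equip the union of these faces with the measure $|X_n|\H^2$. Starting from a point $y$ of this union with $t<1$, follow $X$ across the next cell, and call $\Phi(y)$ the exit point. Except for $y$ in finitely many lines, $\Phi(y)$ lies in the same union. The map $\Phi$ is injective and preserves the measure. Thus for almost every $y$ we can iterate $\Phi$ either until we reach $\{t=1\}$ or forever. Orbits starting in a bounded set stay in a bounded set, which has finite measure. If a set of points of positive measure had infinite orbits, then by Poincar\'e's recurrence theorem some orbit would accumulate at its starting point. This is impossible because time increases. The same argument applies backwards, and the claim follows.

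\smallskip
2. \emph{A reduction.} It is enough to treat the case where
\begin{equation}\label{eq:once}
\text{$P$ lies in one plane and meets each stream line at most once,}
\end{equation}
provided we show that $\tilde u\in\{u,w^*\}$ outside an arbitrarily small neighborhood of $P$.

Indeed, choose $\rho>0$ such that \eqref{eq:pure} holds in $B_\rho(x)\subset\Omega$ for all $x\in P$, and let $t_0=\rho/(2\Lambda)$. After discarding a small area, $P$ is a finite disjoint union of convex polygons $P^j$ of diameter less than $t_0$. On $P$ we have $\nu\cdot X=g(w^*)\neq0$. Let $C^j$ be the union of the segments obtained by following $X$ from the points of $P^j$ for a time $t_0$, forwards and backwards. This compact set meets $P$ only in $P^j$.

Now treat the $P^j$ in turn, each time keeping all new values other than $w^*$ away from the other sets $C^i$. Stream lines avoid the cells with value $w^*$. So, when the turn of $P^j$ comes, a stream line through a surviving point of $P^j$ still contains the two segments above, and it cannot meet $P^j$ again. From now on we assume \eqref{eq:once}.

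\smallskip
3. \emph{Trapezoids.} In case (i) set $c=a$. Write $v(w)=f(w)-f(b)$, so that $\nu\cdot v=g$ and $v(c)$ is tangent to $P$. Choose interior points $c_\pm$ of $I$ with $\pm g(c_\pm)>0$. For each sign the values $b,c,c_\pm,w^*$ are distinct, so
\begin{equation}\label{eq:basis}
(e_0,e_1,e_2)=\pm\big(v(c),v(c_\pm),v(w^*)\big)
\end{equation}
is a basis of $\R^3$ with $\nu\cdot e_0=0$, $\nu\cdot e_1>0$ and $\nu\cdot e_2\neq0$.

Fix a trapezoid in the plane of $P$ with two sides parallel to $v(c)$. We call its other two sides \emph{ends}, and we require that, for each sign in \eqref{eq:basis}, the end reached by moving in the direction $e_0$ be parallel to $\operatorname{span}(e_1,e_2)$. By Step 1 and Vitali's theorem, we can cover $P$ up to a small area by finitely many disjoint closed homothetic copies $T$ of it. We can do so in such a way that they have disjoint convex, relatively open neighborhoods $T'\subset P$, on each of which the stream lines exist and have affine vertices.

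The stream lines through $T'$ fill an open tube $W$, made of finitely many prisms. By \eqref{eq:once} different tubes are disjoint. We will modify $u$ only inside $W$, so we may consider a single $T$. Let $W^+$ be the prism of $W$ adjacent to $T'$ on the side of $\nu$. There $u=b$ and $X=v(w^*)$.

\smallskip
4. \emph{The cross-section.} We use three small parameters: $r$ and $\delta$ are chosen first, and then $h\to0$. Constants $C$ do not depend on them.

Project orthogonally onto $v(c)^\perp$. The image of $T$ is a segment. Divide it into intervals of length $r$, and shorten each of them by $r^2$ at both endpoints. On the $j$-th shortened interval erect a set $S_j$, on the side of $\nu$, as follows.

In case (ii), $S_j$ is a rectangle of height $h$. In case (i), $S_j$ is a row of translates of one triangle of diameter $h$, whose bases tile the interval and whose other two sides have outer normals $\nu_1$ and $\nu_2$. Since $\nu=\alpha_1\nu_1+\alpha_2\nu_2$, such a triangle exists, and these two sides are $\alpha_1$ and $\alpha_2$ times as long as the base. The translates touch only at the endpoints of their bases. In both cases the sets $S_j$ have total perimeter at most $C$ and total area at most $Ch$.

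\smallskip
5. \emph{The construction at an end.} Fix a sign in \eqref{eq:basis} and a point $\bar x$ of the corresponding end. We use the coordinates
\[
x=\bar x+pe_0+\sigma e_1+qe_2,\qquad z=\sigma+\kappa q,\qquad \kappa=\frac{\nu\cdot e_2}{\nu\cdot e_1}\neq0 .
\]
Then $z$ is a positive multiple of the height above $P$, the end lies in $\{p=z=0\}$, and $T\subset\{p\leq0\}$. The pair $(q,z)$ gives coordinates on the cross-section, in which
\[
S_j\subset Y_j\times[0,Ch].
\]
Here the $Y_j$ are intervals in a fixed bounded set, of length at most $Cr$ and at mutual distance at least $r^2/C$. Choose $\sigma_j$ so that $\min_{q\in Y_j}(\sigma_j+\kappa q)=r$, and define
\begin{gather*}
\phi=p+\delta q+z,\qquad S_j'=\{(-\delta q-z,\,q):(q,z)\in S_j\},\\
\ell_j(p,q)=\H^1(\{q'>q:(p,q')\in S'_j\}),\qquad \ell_j(p)=\ell_j(p,-\infty).
\end{gather*}
On $S_j'$ we have $-Ch\leq p+\delta q\leq0$. Hence $\ell_j\leq Ch/\delta$, and for small $h$ the projections of the $S_j'$ on the $p$-axis lie in disjoint intervals of length at most $C\delta r$.

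We claim that there are arbitrarily small $\delta$ such that, for small $h$,
\begin{equation}\label{eq:unimodal}
\text{$p\mapsto\ell_j(p)$ is first nondecreasing and then nonincreasing.}
\end{equation}
In case (ii) this holds because $S_j'$ is convex. In case (i), up to a translation in $q$, the set $S_j$ consists of $M$ translates, by $0,\lambda,\dots,(M-1)\lambda$, of a triangle with vertices $(0,0)$, $(\lambda,0)$ and $\lambda(q_0,z_0)$. Here $q_0$ and $z_0>0$ are fixed, and $M\to\infty$ as $h\to0$. Choose $\delta$ so that $k=q_0+z_0/\delta$ is an integer larger than $1$; we do this separately at the two ends. The values of $-p$ at the three vertices are then $0$, $\delta\lambda$ and $k\delta\lambda$. So $\ell_j(p)$ is affine between consecutive multiples of $\delta\lambda$, and
\[
\ell_j(-n\delta\lambda)=\sum_{i=0}^{M-1}s_{n-i}\qquad(n\in\mathbb Z)
\]
for a nonnegative sequence $(s_l)$ supported in $\{0,\dots,k\}$. This sum is nondecreasing for $n\leq M-1$ and nonincreasing for $n\geq k$, which gives \eqref{eq:unimodal} once $M>k$.

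The function $\ell_j(p,q)$ is piecewise affine, with a Lipschitz constant $C_\delta$ independent of $h$. Indeed, the sides of the convex polygons forming $S_j'$ have directions independent of $h$ and not parallel to the $q$-axis, and each line $\{p=\text{const}\}$ meets at most $C/\delta$ of these polygons.

We now define three kinds of sets.
\begin{itemize}
\item The \emph{body} consists of the points that project into $\bigcup_jS_j$ and satisfy $\phi<0$ for both ends.
\item The $j$-th \emph{riser} at the given end is
\[
\{(p,q)\in S_j',\ \ \phi>0,\ \ \sigma<\sigma_j+\ell_j(p,q)\}.
\]
It is made of segments parallel to $e_1$. They start on the terminal face of the body and stop at a height $z\in[r,Cr]$.
\item The $j$-th \emph{pipe} at the given end begins with
\begin{equation}\label{eq:pipe}
W^+\cap\{\sigma_j+\ell_j(p,q)<\sigma<\sigma_j+\ell_j(p)\}.
\end{equation}
This set is made of segments parallel to $e_2$, which start on top of the riser and stop when they leave $W^+$. We continue them along their stream lines up to $\partial\Omega$, forwards in time for the sign $+$ and backwards for the sign $-$.
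\end{itemize}
The body lies within $C(\delta+h)$ of $T$, and the risers lie within $C(r+\delta)$ of their end. For small parameters, the interiors of these sets are therefore contained in $W^+$.

\smallskip
6. \emph{The new solution.} We check that all these sets have disjoint interiors. Since $\kappa\neq0$, the stream lines that meet the risers or pipes of one end cross $T'$ within $C(r+\delta)$ of that end. So the two ends do not interfere. At a given end, the risers and the sets \eqref{eq:pipe} with different indices $j$ have disjoint ranges of $p$. In particular, different pipes follow different stream lines. The $j$-th riser and the $j$-th set \eqref{eq:pipe} lie on opposite sides of the graph
\[
G_j=\{\sigma=\sigma_j+\ell_j(p,q)\},
\]
and the body and the risers lie on opposite sides of $\{\phi=0\}$.

It remains to compare the pipes with the body, on which $p+\delta q\leq0$ and $z\leq Ch$. For a point of \eqref{eq:pipe} there is $q'<q$ with $(p,q')\in S_j'$. If also $p+\delta q\leq0$, then $q-q'\leq Ch/\delta$, and so
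\[
z\geq\sigma_j+\kappa q'-Ch/\delta\geq r/2 .
\]
Thus the pipes stay away from the body.

Define $\tilde u=c$ on the body, $\tilde u=c_\pm$ on the risers of the two ends, $\tilde u=w^*$ on the pipes, and $\tilde u=u$ elsewhere. Let $Z$ be the relative closure of the modified region. With the notation of either end, the field $\pm(f(\tilde u)-f(u))$ equals $e_0$ on the body, $e_1$ on the risers and $\pm X$ on the pipes, and $\pm X=e_2$ in $W^+$.

This field is tangent to all lateral walls, and its normal component is continuous across the old faces inside the pipes. The same is true across $\{\phi=0\}$, because $\partial_{e_0}\phi=\partial_{e_1}\phi=1$. Finally, $G_j$ is a level set of $\psi=\sigma-\ell_j(p,q)$, and
\[
\mathbf 1_{S_j'}\,\partial_{e_1}\psi=\mathbf 1_{S'_j}=\partial_{e_2}\psi ,
\]
so the normal component is continuous across $G_j$ as well. Hence $\dv f(\tilde u)=0$, and $\tilde u$ is a polyhedral solution. Away from $T$ its only new value is $w^*$, as required in Step 2.

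\smallskip
7. \emph{Areas.} The lateral walls of the risers have total area at most $Cr$, and their bases have total area at most $Ch$. The $j$-th pipe has cross-section
\[
R_j=\{(p,\sigma):\sigma_j<\sigma<\sigma_j+\ell_j(p)\}.
\]
By \eqref{eq:unimodal} the perimeter of $R_j$ is at most $C(\delta r+h/\delta)$, and its area equals that of $S_j'$. The stream lines of $W$ transport cross-sections by finitely many fixed affine maps, and there are at most $C/r$ pipes. So the walls generated by the curves $\partial R_j$ have total area at most $C(\delta+h/(\delta r))$. For the same reason the pipes meet $J_u$ in an area at most $Ch$, and $|Z|\leq Ch$. The rest of the boundary of the $j$-th pipe lies in $G_j\cap\{-Ch\leq p+\delta q\leq0\}$, and these parts have total area at most $C_\delta h$.

The only other jumps of $\tilde u$ in $Z$ are the lateral walls of the body; in case (i) the bottom wall is not a jump. They have the two new types, and total areas $\alpha_i\H^2(T)+O(r+\delta+h)$. We take for $P_1$ and $P_2$ slightly smaller compact polygons inside these walls. Choosing $r$ and $\delta$ small, and then $h$ small, we obtain (a), (b) and (c).
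\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
1. Fix $0<\theta\leq\frac14$. Let $P$ be one of the patches of $K$, of type $(a,b,\nu)$ and with profile $g$. Set
\[
a'=a+\theta(b-a),\qquad b'=b-\theta(b-a).
\]
Let $\nu_1$ and $\nu_2$ be the unit vectors in the directions of $-N(a,a',b)$ and $N(a,b',b)$. By \eqref{eq:cubic} the corresponding profiles are positive multiples of
\[
D\,(w-a)(w-a')(b-w)\qquad\text{and}\qquad D\,(w-a)(b'-w)(b-w).
\]
Call them $g_1$ and $g_2$. We have $g_1(a')=g_2(b')=0$, while $g_1(b')$ and $g_2(a')$ are positive. Hence $\nu_1,\nu_2$ form a basis of $(f(b)-f(a))^\perp$, and we can write $\nu=\alpha_1\nu_1+\alpha_2\nu_2$. Then $g=\alpha_1g_1+\alpha_2g_2$. Evaluating at $b'$ and $a'$ shows that $\alpha_1,\alpha_2>0$.

In $(a,b)$ the function $g_1$ is negative exactly on $(a,a')$, and $g_2$ exactly on $(b',b)$. The bounds on $D$ give
\[
\int_a^bg_i^-\leq\frac{2\,\theta^3/6}{(1-\theta)^4/12}\int_a^bg_i^+\leq13\,\theta^3\int_a^bg_i^+ .
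\]
Let $A^\pm=\sum_i\alpha_i\int_a^bg_i^\pm$. Since $13\theta^3\le\frac12$, we conclude that
\begin{equation}\label{eq:cost}
A^+=\int_a^bg+A^-,\qquad 0\leq A^-\leq26\,\theta^3\int_a^bg .
\end{equation}

2. Apply Lemma \ref{lem:insert}(i) to $P$. Then apply Lemma \ref{lem:insert}(ii) to the two resulting patches, with $c=a'$ and $c=b'$ respectively. Keep the patches of types $(a',b,\nu_1)$ and $(a,b',\nu_2)$. These types are regular, and their profiles are positive between the two states. Up to arbitrarily small errors, the kept patches carry the production $A^+\H^2(P)$, and the total mass of $m^-$ has grown by at most $2A^-\H^2(P)$. Here we use (c) and the fact that the densities of $m^\pm$ are bounded by a constant depending only on $f$ and $I$.

Do this for every patch of $K$. By \eqref{eq:cost}, for any $\eps'>0$ we obtain a polyhedral solution $u'$ with $\|u'-u\|_{L^1}\leq\eps'$ and a front $K'$ of strength at most $(1-\theta)L$, in the $\eps'$-neighborhood of $K$, such that
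\begin{gather*}
\mu_u(K)-\eps'\leq\mu_{u'}(K')\leq(1+26\theta^3)\mu_u(K),\\
m^-_{u'}(\Omega)\leq m_u^-(\Omega)+52\,\theta^3\mu_u(K)+\eps' .
\end{gather*}

3. Repeat Step 2 a total of $n=\lceil\theta^{-1}\log(1/\tau)\rceil$ times. The final front has strength at most $\tau L$. The total mass of $m^-$ has grown by at most
\[
52\,n\theta^3e^{26n\theta^3}\mu_u(K)+n\eps',
\]
and each of the other errors is at most $n\eps'$. Since $n\theta^3\to0$ as $\theta\to0$, it suffices to choose $\theta$ small and then $\eps'$ small.\qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
1. Fix interior points $a<b<c$ of $I$. Let $u_0$ be a planar jump of type $(a,b,\nu)$, with $\nu$ in the direction of $N(a,b,c)$. By \eqref{eq:cubic} we have $m^-_{u_0}=0$. The plane has infinite area in $\Omega$, so it contains a front $K_0$ with $\mu_{u_0}(K_0)\geq2$.

Fix $0<\eps\leq\frac12$. We construct polyhedral solutions $u_k$, with fronts $K_k$ of strength at most $2^{-k}(b-a)$. Given $u_k$ and $K_k$, choose $r_k\in(0,1)$, with $r_k\leq r_{k-1}/2$ if $k\geq1$, such that $u_k$ has the form \eqref{eq:pure} in $B_{2r_k}(x)\subset\Omega$ for every $x\in K_k$. Then obtain $u_{k+1}$ and $K_{k+1}$ from Proposition \ref{prop:main}, with $\tau=\frac12$ and tolerance $2^{-k-1}\eps r_k^3$.

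The closed $r_k$-neighborhoods $U_k$ of $K_k$ decrease to a compact set $K$. The functions $u_k$ converge to a solution $u:\Omega\to I$ of \eqref{eq:law}, and
\begin{equation}\label{eq:seq}
\|u-u_k\|_{L^1}\leq2^{-k}\eps r_k^3,\qquad m^-_{u_k}(\Omega)\leq\eps,\qquad m^+_{u_k}(K_k)\geq2-\eps .
\end{equation}

2. For $\varphi\in C^1_c(\Omega)$ we have $|\int\varphi\,d\mu_{u_k}|\leq C\|\nabla\varphi\|_{L^1}$, with $C$ independent of $k$. Therefore the nonnegative measures $m^+_{u_k}=\mu_{u_k}+m^-_{u_k}$ are locally uniformly bounded. Along a subsequence, $m^\pm_{u_k}$ converge locally weakly$^*$ to Radon measures $m^\pm$. Passing to the limit in \eqref{eq:prod} gives
\[
|\mu_u^\eta|\leq\max_I|\eta''|\,(m^++m^-),\qquad \mu_u=m^+-m^- .
\]
In particular $u$ has finite entropy production. Each $U_j$ is compact and contains $K_k$ for $k\geq j$, so \eqref{eq:seq} gives $m^+(U_j)\geq2-\eps$. Since $m^-(\Omega)\leq\eps$, we obtain
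\[
\mu_u(K)\geq2-2\eps\geq1 .
\]

3. Let $x\in K$. In $B_{r_k}(x)$ the function $u_k$ takes at most two values, which differ by at most $2^{-k}(b-a)$. By \eqref{eq:seq},
\begin{equation}\label{eq:osc}
\osc(u,B_{r_k}(x))\leq C2^{-k}\to0\qquad\text{for every }x\in K .
\end{equation}
At a jump point, $\osc(u,B_r(x))$ tends to half the size of the jump as $r\to0$. Thus $K\cap J_u=\emptyset$.

\smallskip
4. If $d>2$, some pair of components of $F$ satisfies \eqref{eq:hyp}. We carry out the construction in the corresponding variables, let $u$ be independent of the others, and replace $K$ by $K\times[0,1]^{d-2}$. The conclusions of Steps 2 and 3, including \eqref{eq:osc}, remain true.

It remains to prove the last assertion of the theorem. The measure $\mu_u$ is the divergence of a bounded field, so $|\mu_u|\ll\H^d$ by \cite{CF}. It is therefore enough to consider a $C^1$ hypersurface $R$, on which $\mu_u\llcorner R=\vartheta\,\H^d\llcorner R$ for some density $\vartheta$. Fix a nonzero $\varphi\in C_c^1(B_1)$ with $\varphi\geq0$. At $\H^d$-almost every $x\in R$ the function $\vartheta$ has a Lebesgue point and $|\mu_u|\llcorner(\Omega\setminus R)$ has zero $d$-dimensional density \cite[Theorem~2.56]{AFP}. At such a point
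\[
r^{-d}\int\varphi\Big(\frac{y-x}r\Big)\,d\mu_u(y)\longrightarrow\vartheta(x)\int_{T_xR}\varphi\,d\H^d\qquad\text{as }r\to0 .
\]
On the other hand, $\mu_u=-\dv(\Psi_\eta(u)-\Psi_\eta(w))$ for every constant $w$, where $\eta$ is the quadratic entropy. So the absolute value of the left-hand side is at most $C\,\osc(u,B_r(x))$. By \eqref{eq:osc}, $\vartheta=0$ almost everywhere on $K\cap R$.\qed

\section{Final remarks}

\subsection{Lebesgue points}
In Lemma \ref{lem:insert}(ii) the value $c$ need not lie between $a$ and $b$. We can therefore let the two states of a weak jump drift as the scale decreases, and this answers (Q2). The resulting set is built like an iterated Venetian blind \cite{Fal}.

\begin{theorem}\label{thm:leb}
Under the assumptions of Theorem \ref{thm:main}, there exist a solution $u$ of \eqref{eq:law} with finite entropy production and a compact set $K$ with $\H^d(K)>0$, no point of which is a Lebesgue point or a jump point of $u$.
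\end{theorem}

\begin{proof}
1. Let first $d=2$. For a patch $P$ set
\[
\Theta(P)=\sup_{x\in\R^3,\ s>0}s^{-2}\H^2(P\cap B_s(x)).
\]
We claim that in Lemma \ref{lem:insert} we can also achieve
\begin{equation}\label{eq:theta}
\Theta(P_i)\leq\max\{\Theta(P),2\pi\}+\eps
\end{equation}
for $i=1,2$ in case (ii), and for $i=1$ in case (i) if $\alpha_1=1$ and $\nu\cdot\nu_1\geq\frac12$.

In these cases, after a small trimming, $P_i$ is obtained from disjoint pieces of $P$ by rigid motions that displace points by at most $h$. Each piece is either translated along $\nu$, or rotated by at most $\pi/3$ about an edge of the base of its triangular prism. The patch $P$ lies in finitely many parallel planes. Let $4s_0>0$ be a lower bound for their mutual distances, and take $h<s_0$ throughout. A ball of radius $s\leq s_0$ meets only the part of $P_i$ built on one of these planes. This part projects orthogonally onto the plane, injectively and with Jacobian at least $\frac12$. So its area in the ball is at most $2\pi s^2$. For $s>s_0$ the area of $P_i$ in the ball is at most $\Theta(P)(s+h)^2$. Taking $h$ small gives \eqref{eq:theta}.

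\smallskip
2. Choose a sequence $(w_k)_{k\geq-1}$ of distinct interior points of $I$, with $w_0<w_1<w_{-1}$, that does not converge and satisfies $\sum_k|w_{k+1}-w_k|^2<\infty$. Let $n_k$ be the unit vector in the direction of $N(w_{k-1},w_k,w_{k+1})$. We take all the $w_k$ in an interval so short that $n_k\cdot n_{k+1}\geq\frac12$. By \eqref{eq:cubic}, $n_k$ and $n_{k+1}$ are linearly independent and orthogonal to $f(w_{k+1})-f(w_k)$.

Start with a planar jump $u_0$ of type $(w_0,w_1,n_0)$, for which $m^-_{u_0}=0$, and with a patch $K_0$ of area $1$. Suppose that $u_k$ has a patch $K_k$ of type $(w_k,w_{k+1},\pm n_k)$. Apply Lemma \ref{lem:insert}(i) with
\[
\nu_1=\pm n_{k+1},\qquad\alpha_1=1,\qquad\alpha_2\nu_2=\pm(n_k-n_{k+1}),
\]
and note that $\alpha_2\leq1$. Then apply Lemma \ref{lem:insert}(ii) to $P_1$, with $c=w_{k+2}$. This gives a solution $u_{k+1}$ with a patch $K_{k+1}$ of type $(w_{k+1},w_{k+2},\mp n_{k+1})$.

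Choose radii $r_k$ and summable tolerances as in Subsection \ref{sec:proof}. We can then ensure that $\frac12\leq\H^2(K_k)\leq1$ and, by \eqref{eq:theta}, that $\sup_k\Theta(K_k)<\infty$. Every profile satisfies $\int_a^b|g|\leq C(b-a)^2$, so
\[
m^-_{u_{k+1}}(\Omega)\leq m^-_{u_k}(\Omega)+C|w_{k+1}-w_k|^2+C|w_{k+2}-w_{k+1}|^2+2^{-k}.
\]
As in Subsection \ref{sec:proof}, the $u_k$ converge to a solution $u$ with finite entropy production, and the closed $r_k$-neighborhoods of $K_k$ decrease to a compact set $K$.

\smallskip
3. For every $x\in K$ we have $\fint_{B_{r_k}(x)}|u-w_k|\to0$. Since $(w_k)$ does not converge, the rescalings $u(x+r\,\cdot)$ have no limit as $r\to0$. Hence $x$ is neither a Lebesgue point nor a jump point. Any weak$^*$ limit point of the measures $\H^2\llcorner K_k$ is a nonzero measure on $K$ that gives mass at most $Cs^2$ to balls of radius $s$. Thus $\H^2(K)>0$. For $d>2$ we add variables as before, and take the product of this measure with Lebesgue measure on $[0,1]^{d-2}$.
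\end{proof}

\subsection{Kruzhkov solutions}\label{sec:kru}
For $d=2$ and every $\eps\in(0,\frac12]$, the solution built in Subsection \ref{sec:proof} is within $\eps$ in $L^1$ of an admissible planar shock and has $\mu_u(K)\geq1$. By \eqref{eq:prod} it also satisfies
\[
\mu_u^\eta\geq-\max_I\eta''\;m^-\quad\text{for every convex }\eta\in C^2(\R),\qquad m^-(\Omega)\leq\eps .
\]
So the production outside the jump set does not become small when the violation of the entropy inequalities does. Our method cannot reach $\eps=0$, because the pipes and the weak jumps are not admissible. Whether (Q1) holds for Kruzhkov solutions when $d\geq2$ is not decided here. For (Q2), Theorem \ref{thm:leb} and Silvestre's continuity theorem \cite{Sil} together show that the sign condition does change the answer.

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

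\bibitem{BM} S.~Bianchini, E.~Marconi, \emph{On the structure of $L^\infty$-entropy solutions to scalar conservation laws in one-space dimension}, Arch. Ration. Mech. Anal. 226 (2017), 441--493.

\bibitem{CF} G.-Q.~Chen, H.~Frid, \emph{Divergence-measure fields and hyperbolic conservation laws}, Arch. Ration. Mech. Anal. 147 (1999), 89--118.

\bibitem{COW} G.~Crippa, F.~Otto, M.~Westdickenberg, \emph{Regularizing effect of nonlinearity in multidimensional scalar conservation laws}, in: Transport equations and multi-D hyperbolic conservation laws, Lect. Notes Unione Mat. Ital. 5, Springer, 2008.

\bibitem{DOW} C.~De~Lellis, F.~Otto, M.~Westdickenberg, \emph{Structure of entropy solutions for multi-dimensional scalar conservation laws}, Arch. Ration. Mech. Anal. 170 (2003), 137--184.

\bibitem{DR} C.~De~Lellis, T.~Rivi\`ere, \emph{The rectifiability of entropy measures in one space dimension}, J. Math. Pures Appl. 82 (2003), 1343--1367.

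\bibitem{DW} C.~De~Lellis, M.~Westdickenberg, \emph{On the optimality of velocity averaging lemmas}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 1075--1085.

\bibitem{DN} G.~Del~Nin, \emph{Rectifiability of the jump set of locally integrable functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 22 (2021), 1233--1240.

\bibitem{Fal} K.~J.~Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc. London Math. Soc. (3) 53 (1986), 48--64.

\bibitem{LO} X.~Lamy, F.~Otto, \emph{On the regularity of weak solutions to Burgers' equation with finite entropy production}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{Mar1} E.~Marconi, \emph{The rectifiability of the entropy defect measure for Burgers equation}, J. Funct. Anal. 283 (2022).

\bibitem{Mar2} E.~Marconi, \emph{On the structure of weak solutions to scalar conservation laws with finite entropy production}, Calc. Var. Partial Differential Equations 61 (2022).

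\bibitem{MS} S.~M\"uller, V.~\v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. (2) 157 (2003), 715--742.

\bibitem{Ser} D.~Serre, \emph{Asymptotic stability of scalar multi-D inviscid shock waves}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 24 (2023).

\bibitem{Sil} L.~Silvestre, \emph{Oscillation properties of scalar conservation laws}, Comm. Pure Appl. Math. 72 (2019), 1321--1348.

\end{thebibliography}

\end{document}
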